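\documentclass{amsart}

\usepackage{amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}
\swapnumbers

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\newcommand\Z{\mathbb{Z}}
\newcommand\Q{\mathbb{Q}}
\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\Sph{\mathbb{S}}
\newcommand\J{\mathcal{J}}
\newcommand\M{\mathcal{M}}
\newcommand\lie{\mathfrak}
\newcommand\abs[1]{\lvert#1\rvert}
\newcommand\norm[1]{\lVert#1\rVert}

\begin{document}

\title[Hamiltonian actions and closed Lee orbits]{Hamiltonian actions on
conformal symplectic manifolds and the Weinstein conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

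\subjclass[2020]{53D20; 53D35; 37J46}

\keywords{Conformal symplectic manifolds; moment maps; Lee vector field;
Weinstein conjecture.}


\begin{abstract}
The Lee vector field of a compact exact conformal symplectic manifold need not
have a closed orbit. We prove that it has one whenever a compact connected Lie
group acts nontrivially with a moment map. The action need not be of Lee type and
need not preserve the conformal symplectic form. We also prove the Weinstein
conjecture, in all dimensions and for all contact forms, for closed contact
manifolds whose contact structure admits a nontrivial circle action.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

In 1979 Weinstein~\cite{We79} proposed the conjecture that is now stated as
follows: the Reeb vector field of every contact form on a closed manifold has a
closed orbit. It was proved by Viterbo~\cite{Vi87} for hypersurfaces of contact
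type in $\R^{2n}$, by Hofer~\cite{Ho93} for overtwisted three-manifolds, and by
Taubes~\cite{Ta07} for all three-manifolds. In higher dimensions many results go
back to the discovery of Hofer and Viterbo~\cite{HV92} that families of
holomorphic spheres force closed orbits. On closed symplectic manifolds symmetry
is a source of such spheres: McDuff~\cite{Mc09} showed that a nontrivial
Hamiltonian circle action makes the manifold uniruled.

In conformal symplectic geometry the part of the Reeb field is played by the
\emph{Lee vector field} $A$. Belgun, Goertsches and Petrecca~\cite{BGP19} and
Chen, Sjamaar and Yang~\cite{CSY19} proved convexity theorems for Hamiltonian
actions \emph{of Lee type}, that is, actions which have $A$ among their
generating vector fields. For such actions the moment polytope detects closed Lee
orbits. Indeed, let $\xi$ generate a circle subgroup. At a nonzero extremum of
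the component $\Phi^\xi$ of the moment map we have $\xi_M=\Phi^\xi A$. If the
action preserves the conformal symplectic form, this equality holds along the
whole circle orbit. A conformal change of the form generally destroys the
invariance, the Lee type condition and the convexity of the moment image, and it
alters the Lee flow completely. Nor is there a general existence theorem to fall
back on, since Allais and Arnaud found compact examples with no closed Lee orbit;
see~\cite{AA24,Ar26}. Our main result is that on an exact manifold the existence
of an action with a moment map is enough.

\begin{theorem}\label{theorem;main}
Let $(M,\omega,\theta)$ be a compact connected conformal symplectic manifold such
that $\omega$ is $d_\theta$-exact. Suppose that a compact connected Lie group acts
nontrivially on $M$ in a weakly Hamiltonian fashion. Then the Lee vector field has
a nonconstant closed orbit. So does the Hamiltonian vector field of every positive
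function on $M$.
\end{theorem}

The contact counterpart is the following.

\begin{theorem}\label{theorem;weinstein}
Let $Q$ be a closed connected cooriented contact manifold on which a compact
connected Lie group acts nontrivially by contactomorphisms. Let $\alpha$ be any
contact form defining the contact structure.
\begin{enumerate}
\item The Reeb vector field of $\alpha$ has a closed orbit.
\item If some circle subgroup acts nontrivially and its orbits have finite order in
$H_1(Q;\Z)$, then there is a nonempty finite collection of closed Reeb orbits whose
total homology class is $0$.
\end{enumerate}
\end{theorem}

The conclusion of (2) is the strong Weinstein conjecture of~\cite{ACH05}. For
invariant $\alpha$, part~(1) follows from the elementary argument above;
cf.~\cite{Ba90}. For arbitrary $\alpha$ the closest earlier result known to us is
that of Albers, Fuchs and Merry~\cite{AFM15}, who deduce the Weinstein conjecture
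from the existence of a positive loop of contactomorphisms. Their theorem covers
circle actions with positive moment map, the contact analogue of actions of Lee
type. For Liouville domains, Irie~\cite{Ir11} obtained closed orbits from circle
actions with noncontractible orbits. Part~(1)requires no sign condition on the moment map, no filling, and no hypothesis on the
orbits or the fixed points. To our knowledge both theorems are new. They give no
bound on the period, and we leave the non-exact case of
Theorem~\ref{theorem;main} open.

In Section~\ref{section;preliminary} both results are reduced to
Theorem~\ref{theorem;cocompact}, a statement about contact manifolds with a
cocompact symmetry group. Its proof is by contradiction.
Section~\ref{section;level} shows that, in the absence of closed orbits, a
holomorphic curve cannot cross a long piece of the symplectization. In
Section~\ref{section;frame} we study perturbed holomorphic spheres in a frame which
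rotates with the action. The moment map prevents such a sphere from being nearly
rotation invariant, and finitely many Fourier coefficients detect this. In
Section~\ref{section;family} we arrange the spheres in an equivariant family of
degree one over $\Sph^{2N+1}$, on which these coefficients must have a common zero.
No virtual techniques or gluing theorems are used.

Several of the ingredients are borrowed. Perturbed spheres with a long neck come
from Gromov~\cite{Gr85} and~\cite{HV92}, and the change of frame by a Hamiltonian
loop from Seidel~\cite{Se97}. Families over $\Sph^{2N+1}$ are standard in
equivariant Floer theory~\cite{BO17}. The last step is the Borsuk--Ulam principle
behind the index of Fadell and Rabinowitz~\cite{FR78}. Much finer estimates on level
sets of holomorphic curves than ours are in Fish and Hofer~\cite{FH23}.

\section{Preliminaries}\label{section;preliminary}

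\subsection*{Notation and conventions}

We write $\Sph^1=\R/\Z$ and regard the Riemann sphere $\Sph^2$ as the cylinder
$\R\times\Sph^1$, with holomorphic coordinate $s+it$, together with two poles.
Closed orbits may be multiply covered.

\subsection*{Conformal symplectic structures}

We use the terminology of~\cite{CSY19}. A \emph{conformal symplectic structure}
$(\omega,\theta)$ on $M$ consists of a nondegenerate $2$-form and a closed $1$-form
with $d_\theta\omega=0$, where $d_\theta=d+\theta\wedge{}$. The \emph{Hamiltonian
vector field} $X_h$ of a function $h$ is given by $\iota(X_h)\omega=d_\theta h$, and
the \emph{Lee vector field} is $A=X_1$. An action of a Lie group $K$ is \emph{weakly
Hamiltonian} if there is a map $\Phi\colon M\to\lie{k}^*$ with
$\iota(\xi_M)\omega=d_\theta\Phi^\xi$ for all $\xi\in\lie{k}$.

For $h>0$ the pair $(\omega/h,\theta+d\log h)$ is again conformal symplectic, and
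its Lee vector field is $X_h$. Such a conformal change preserves the exactness of
the form and the property of an action of being weakly Hamiltonian.

Let $p\colon\tilde{M}\to M$ be the smallest covering on which $\theta$ becomes exact,
say $p^*\theta=df$, and let $\Gamma$ be the covering group. Then
$\gamma^*f=f+\chi(\gamma)$ for an injective homomorphism $\chi\colon\Gamma\to\R$.
The form $\tilde\omega=e^fp^*\omega$ is symplectic and
$\gamma^*\tilde\omega=e^{\chi(\gamma)}\tilde\omega$. The lift of $X_h$ is the ordinary
Hamiltonian vector field of $e^fp^*h$.

\subsection*{Reduction to a contact statement}

The following theorem is proved in
Sections~\ref{section;level}--\ref{section;family}.

\begin{theorem}\label{theorem;cocompact}
Let $\alpha$ be a contact form on a connected manifold $Q$. Let $G$ be a group of
diffeomorphisms of $Q$ which preserve $\alpha$ and a Riemannian metric, and suppose
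that the $G$-translates of some compact set cover $Q$. Suppose that $\Sph^1$ acts
nontrivially on $Q$, preserving $\ker\alpha$ and commuting with $G$. Let
$o\in H_1(Q;\Z)$ be the class of its orbits. Then there is a nonempty finite
collection of closed Reeb orbits of $\alpha$ whose total class lies in
$\{0,o,-o\}$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{theorem;weinstein}]
The circle subgroups of a compact connected Lie group generate a dense subgroup, so
one of them acts nontrivially. Apply Theorem~\ref{theorem;cocompact} with $G$
trivial. If $mo=0$ with $m\ge1$, replace each Reeb orbit by its $m$-fold cover.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem;main}]
By a conformal change, the second assertion follows from the first. We may again
assume the group to be $\Sph^1$. Its generating vector field lifts to a complete
Hamiltonian vector field on $\tilde{M}$, whose flow commutes with $\Gamma$. The time
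one map is a covering transformation which preserves $\tilde\omega$, so it is the
identity. Thus $\Sph^1$ acts symplectically on $\tilde{M}$.

Write $\omega=d_\theta\eta$ and let $\tilde\eta$ be the average of $e^fp^*\eta$ over
this action. Then $d\tilde\eta=\tilde\omega$ and
$\gamma^*\tilde\eta=e^{\chi(\gamma)}\tilde\eta$. Put
\[
Q=\tilde{M}\times\R,\qquad\alpha=e^{-f}(dz+\tilde\eta),
\]
where $z$ is the coordinate on $\R$. This is a contact form. Let $G$ be the group of
maps
\[
(y,z)\longmapsto(\gamma y,e^{\chi(\gamma)}z+c),\qquad\gamma\in\Gamma,\quad c\in\R.
\]
It preserves $\alpha$ and the metric $\alpha^2+p^*g_M$, where $g_M$ is any metric on
$M$, and $Q/G=M$ is compact. The circle acts on the first factor of $Q$. This action
preserves $dz+\tilde\eta$ and commutes with $G$. By Theorem~\ref{theorem;cocompact},
the Reeb field $R$ of $\alpha$ has a closed orbit.

We have $d\alpha=e^{-f}\bigl(\tilde\omega-df\wedge(dz+\tilde\eta)\bigr)$. Since
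$\iota(A)\tilde\omega=e^fdf$ and $df(A)=0$, it follows that
\[
R=-A+\bigl(e^f+\tilde\eta(A)\bigr)\frac{\partial}{\partial z}.
\]
So a closed orbit of $R$ projects to a closed orbit of $-A$. The projection is not
constant, because $R=e^f\partial/\partial z$ over a zero of $A$.
\end{proof}

\subsection*{Holomorphic curves}

Polar decomposition assigns to each Riemannian metric $h$ on a symplectic manifold a
compatible almost complex structure $\J(h)$. It depends smoothly and naturally on $h$
and the symplectic form, and it is unchanged when either is multiplied by a positive
function. If $h$ is the metric of a compatible almost complex structure, then $\J(h)$
is that structure.

We use Gromov compactness, and the transversality and orientation theory of
perturbed holomorphic spheres, as in~\cite[Chapters~3, 4, 8 and Appendix~A]{MS12}.
We also use the \emph{monotonicity lemma} \cite[\S\,4.3]{Si94}: on a tame almost
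complex manifold of bounded geometry there are $c,r_0>0$ with the following
property. If a nonconstant compact connected holomorphic curve passes through the
centre of a ball of radius $r\le r_0$ and has its boundary outside the ball, then its
area in the ball is at least $cr^2$.

\section{Level sets of holomorphic curves}\label{section;level}

\subsection*{Notation and conventions}

From here to the end of Section~\ref{section;family} we keep the hypotheses of
Theorem~\ref{theorem;cocompact} and \emph{assume that its conclusion is false}.

Let $W=\R\times Q$ be the symplectization, of dimension $2n$, with first coordinate
$a$. Put $\lambda=e^a\alpha$ and $\Omega=d\lambda$. Let $R$ be the Reeb field and let
$\pi\colon TW\to\ker(da)\cap\ker(\alpha)$ be the projection along $\partial_a$ and $R$.
The group $\R\times G$ acts on $W$, and the translates of a compact set cover $W$.
Using the invariant metric on $Q$, choose an $\R\times G$-invariant compatible almost
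complex structure $J$ which preserves the image of $\pi$ and satisfies
$J\partial_a=R$. Let $g=\Omega({\cdot},J{\cdot})$.

The metric $e^{-a}g$ is the product of $da^2$ and a $G$-invariant metric on $Q$. It is
complete and has bounded geometry, and every $\R\times G$-invariant tensor is bounded
together with all its derivatives. In this section lengths refer to $e^{-a}g$.

\subsection*{Positive curves}

By a \emph{positive curve} we mean a nonempty finite collection $c$ of loops in $Q$
with $\alpha(\dot c)>0$, whose total class lies in $\{0,o,-o\}$. The quantities
\[
P(c)=\int\alpha(\dot c)\,dt,\qquad
D(c)=\int\frac{\abs{\pi\dot c}^2}{\alpha(\dot c)}\,dt
\]
do not depend on the parametrization.

\begin{lemma}\label{lemma;defect}
For every $\Lambda>0$ there is $\kappa>0$ such that $D(c)\ge\kappa$ for all positive
curves $c$ with $P(c)\le\Lambda$.
\end{lemma}

\begin{proof}
Suppose that $P(c_m)\le\Lambda$ and $D(c_m)\to0$. Parametrize so that
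$\alpha(\dot c_m)=1$. A loop of $c_m$ of period $\tau$ has length at most
$\tau+\sqrt{\tau D(c_m)}$. A short loop bounds a disc whose area is at most a constant
times the square of its length, so for small $\tau$ Stokes' theorem gives
\[
\tau\le C\tau\bigl(\tau+D(c_m)\bigr).
\]
Hence for large $m$ the periods are bounded away from $0$, and the number of loops is
bounded.

We have $\dot c_m=R+\pi\dot c_m$ with $\norm{\pi\dot c_m}_{L^2}\to0$. Move each loop
by an element of $G$ so that it meets a fixed compact set. By the Arzel\`a--Ascoli
theorem, along a subsequence each of the moved loops converges uniformly to a closed
Reeb orbit. Moving back, we find that for some large $m$ every loop of $c_m$ is
homotopic to a closed Reeb orbit. This contradicts our standing assumption.
\end{proof}

\subsection*{Barriers}

\begin{proposition}\label{proposition;barrier}
For all $E>0$ and $b\in\R$ there is a number $\ell(E,b)>0$ with the following
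property. Let $I$ be a bounded open interval with upper endpoint $b$. Let $\Sigma$ be
a sphere or a compact cylinder, and let $w\colon\Sigma\to W$ be a smooth map which on
$\{a\circ w\in I\}$ is $J$-holomorphic and has $\Omega$-area at most $E$. If $\Sigma$
is a cylinder, suppose that each boundary loop has class $\pm o$, and either has
length at most $1$ or is disjoint from $a^{-1}(I)$. Then $I\cap a(w(\Sigma))$ has
measure at most $\ell(E,b)$.
\end{proposition}

\begin{proof}
We may assume that $I$ has length at least $3$. Call $y\in I$ \emph{good} if it is a
regular value of $a\circ w$ which is not attained on $\partial\Sigma$. The other values
form a set of measure at most $2$. For good $y$, orient the level set
$\{a\circ w=y\}$ as part of the boundary of $\{a\circ w\le y\}$, and let $c_y$ be its
image in $Q$. Its class lies in $\{0,o,-o\}$. Since $\alpha\circ J=da$, we have
\[
\alpha(\dot c_y)=\abs{d(a\circ w)}>0
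\]
when the level set is traversed with unit speed for a conformal metric on $\Sigma$. So
$c_y$ is empty or a positive curve. Write $P(y)=P(c_y)$ and $D(y)=D(c_y)$, with value
$0$ if $c_y$ is empty.

Where $w$ is holomorphic, the forms $w^*d\alpha$ and $w^*(da\wedge\alpha)$ are
nonnegative. Along the level set their densities are $\abs{\pi\dot c_y}^2$ and
$\abs{d(a\circ w)}^2$. The coarea formula therefore gives
$\int e^yP(y)\,dy\le E$, the integral being taken over the good values. Hence there is
a good $y_1\in(b-3,b)$ with $P(y_1)\le Ee^{3-b}$.

For good $y_0<y_1$ apply Stokes' theorem and the coarea formula to $w^*d\alpha$ on
$\{y_0\le a\circ w\le y_1\}$. Each boundary loop of $\Sigma$ in this region
contributes at most $1$, so
\[
P(y_0)+\int_{y_0}^{y_1}D(y)\,dy\le P(y_1)+2\le\Lambda,\qquad
\text{where }\Lambda=Ee^{3-b}+2.
\]
Thus $P\le\Lambda$ at all good values below $y_1$. By Lemma~\ref{lemma;defect} we have
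$D\ge\kappa$ at those which are attained, so these form a set of measure at most
$\Lambda/\kappa$. Take $\ell(E,b)=\Lambda/\kappa+5$.
\end{proof}

\section{The rotating frame}\label{section;frame}

\subsection*{Notation and conventions}

The circle action lifts to an action $\phi_t$ on $W$ which preserves $\lambda$ and
commutes with $\R\times G$. Let $X$ be its generating vector field and
$\mu=-\lambda(X)$ its moment map, so that $\iota(X)\Omega=d\mu$. The action is
nontrivial, so $\mu\not\equiv0$. Reversing the action if necessary, we assume that
$\mu$ takes a negative value. Neither $a$ nor $J$ need be $\Sph^1$-invariant, but
\[
\bar{a}=\int_0^1a\circ\phi_t\,dt,\qquad
\bar{J}=\J\Bigl(\int_0^1\phi_{t*}g\,dt\Bigr),\qquad
\bar{g}=\Omega({\cdot},\bar{J}{\cdot})
\]
are. By $\R\times G$-invariance there is a constant $C_0>0$ with
\[
\abs{a-\bar{a}}\le C_0,\qquad\abs{\mu}\le C_0e^a,\qquad\abs{da(\J(h)X)}\le C_0
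\]
for all convex combinations $h$ of $g$ and $\bar{g}$.

We make the following choices, in this order.
\begin{enumerate}
\item Put $E=2C_0e^{2C_0+1}+1$ and $\ell_0=\ell(E,-1)+C_0+2$.
\item Choose $x\in W$ with $a(x)=-\ell_0$ and $\mu(x)<0$. Choose a chart centred at
$x$, whose image is the ball of radius $3$ in $\R^{2n}$, on which $\abs{a-a(x)}<1$ and
$\mu\le-\delta$ for some $\delta>0$. Let $U_r$ be the open ball of radius $r$ in this
chart.
\item Choose $b<-2\ell_0$ with $C_0e^{b}<\delta$. Then
$\{\mu\le-\delta\}\subset\{a>b\}$.
\item Choose a smooth function $\rho\colon W\to[0,1]$ of $\bar{a}$ which equals $1$
for $b-C_0\le\bar{a}\le C_0$ and is supported in $\{b-C_0-1<\bar{a}<C_0+1\}$. Put
$H=\rho\mu$ and define $X_H$ by $\iota(X_H)\Omega=dH$. Then $2\sup\abs{H}\le E-1$.
\end{enumerate}

For $T>1$ let $\beta\colon\R\to[0,1]$ be a smooth function which equals $1$ on
$[-T,T]$, vanishes for $\abs{s}\ge T+1$, and is monotone on each half-line. Put
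\[
J_s=\J\bigl(\bar{g}+\beta(s)\rho\,(g-\bar{g})\bigr),\qquad
Y_s=J_s\bigl(\beta(s)X_H-X\bigr).
\]
To a map $u\colon\Sph^2\to W$ we always associate the map
\[
v\colon\R\times\Sph^1\longrightarrow W,\qquad v(s,t)=\phi_{-t}(u(s,t)).
\]
The loops $v(s,{\cdot})$ have class $-o$.

\begin{definition}
A \emph{partial solution} is a smooth map $u\colon\Sph^2\to W$ with
$u(0,0)\in\overline{U}_1$ such that on the set $\{a\circ v>b\}$ we have
\begin{equation}\label{equation;frame}
\partial_sv+J_s\partial_tv=Y_s(v),\qquad
\int_{\{a\circ v>b\}}\abs{\partial_sv}^2\,ds\,dt\le E.
\end{equation}
The norm is that of the metric $\Omega({\cdot},J_s{\cdot})$.
\end{definition}

Nothing is required of $u$ below level $b$. This will allow us to change the equation
there, in Section~\ref{section;family}, without affecting the results of the present
section.

\subsection*{The middle loop}

\begin{lemma}\label{lemma;neck}
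If $T$ is large enough, then for every partial solution the loop $v(0,{\cdot})$ lies in
$U_2$ and has diameter less than $1/8$ in the chart.
\end{lemma}

\begin{proof}
Where $\abs{s}\le T$ and $b<a\circ v<0$ we have $J_s=J$ and $Y_s=0$, so $v$ is
$J$-holomorphic there. Below, $o(1)$ denotes a quantity which tends to $0$ as
$T\to\infty$, uniformly in $u$. Choose $s_-\in[-T,-1]$ and $s_+\in[1,T]$ with
\[
\int_{\{t\,:\,a(v(s_\pm,t))>b\}}\abs{\partial_sv(s_\pm,t)}^2\,dt\le\frac{E}{T-1}.
\]
The part of the loop $v(s_\pm,{\cdot})$ in $\{b<a<0\}$ then has length $o(1)$. Let
$I=(b+1,-1)$. For large $T$ it follows that each of these two loops either misses
$a^{-1}(I)$ or has total length $o(1)$.

So Proposition~\ref{proposition;barrier} applies to $v$ on
$\Sigma=[s_-,s_+]\times\Sph^1$. The interval $a(v(\Sigma))$ contains $a(v(0,0))$, which
lies in $I$ at distance more than $\ell(E,-1)$ from both endpoints. Therefore
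$a(v(\Sigma))\subset I$. Thus $v$ is holomorphic on all of $\Sigma$ and both boundary
loops have length $o(1)$. Hence
$\int_\Sigma v^*\Omega=\int_{\partial\Sigma}v^*\lambda=o(1)$. By the monotonicity lemma
$v(\Sigma)$ lies within distance $o(1)$ of the two boundary loops. Being connected, it
has diameter $o(1)$.
\end{proof}

We fix such a $T$ from now on.

\subsection*{Rotation invariant solutions escape}

A solution of~\eqref{equation;frame} which is independent of $t$ is a trajectory of
$Y_s$. Let $\psi_s$ be the flow of $Y_s$, with $\psi_0$ the identity. It exists for all
$s$, since $Y_s$ is bounded in the metric $e^{-a}g$.

\begin{lemma}\label{lemma;escape}
There are numbers $L$ and $S>0$ such that:
\begin{enumerate}
\item $\bar{a}\circ v\le L$ for every partial solution;
\item $\psi_s(\overline{U}_1)\subset\{a>b\}$ for all $s\ge0$, and
$\psi_S(\overline{U}_1)\subset\{\bar{a}>L\}$.
\end{enumerate}
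\end{lemma}

\begin{proof}
(1)~We have $\bar{a}\circ v=\bar{a}\circ u$. Over $\{\bar{a}>C_0+1\}$,
equation~\eqref{equation;frame} says that $u$ is $\bar{J}$-holomorphic of area at most
$E$. The metric $\bar{g}$ has bounded geometry there. If $u$ reaches a high level of
$\bar{a}$, then its connected image passes through the centres of many disjoint balls
of a fixed radius in this region. The monotonicity lemma bounds their number.

(2)~Let $y(s)$ be a trajectory starting in $\overline{U}_1$. Where $\rho=1$ or
$\beta=0$ we have $Y_s=-(1-\beta)J_sX$, and $J_sX$ is the gradient of $\mu$ for the
metric $\Omega({\cdot},J_s{\cdot})$. So $y$ is constant on $[0,T]$. On $[T,T+1]$ the
function $a(y)$ changes by at most $C_0$, so $y$ stays in $\{b<a<0\}$, where $\rho=1$.
For $s\ge T+1$ we have $\dot y=-\bar{J}X$. Hence $\mu(y)$ is nonincreasing throughout.
In particular $\mu(y)\le-\delta$ and $a(y)>b$.

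We claim that $\mu(y(s))\to-\infty$. Use the metric $\bar{g}$ and let $s\ge T+1$. The
function $r=e^{a/2}$ has bounded gradient, and $\abs{\lambda}\le Cr$. Thus
\[
\frac{d}{ds}\mu(y)=-\abs{\dot y}^2,\qquad
\delta\le\abs{\lambda(X)}\le Cr(y)\abs{\dot y}.
\]
If $\mu(y)$ were bounded, then $\int\abs{\dot y}^2\,ds$ would be finite, and the
Cauchy--Schwarz inequality would give $r(y(s))^2=O(s)$. But then
$\abs{\dot y}^2\ge c/s$ for some $c>0$, which is not integrable. This proves the
claim. By monotonicity in $s$ and compactness, the divergence is uniform on
$\overline{U}_1$. Since $\abs{\mu}\le C_0e^a$, it follows that
$\bar{a}\circ\psi_s\to\infty$ uniformly on $\overline{U}_1$.
\end{proof}

\subsection*{Fourier coefficients}

Let $\tau\in\Sph^1$ act on maps $u\colon\Sph^2\to W$ by
\begin{equation}\label{equation;twist}
(\tau\cdot u)(s,t)=\phi_{-\tau}(u(s,t+\tau)).
\end{equation}
This replaces $v(s,t)$ by $v(s,t+\tau)$. Lemma~\ref{lemma;escape} implies that no partial
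solution is fixed by the action. We need a quantitative form of this fact.

\begin{proposition}\label{proposition;fourier}
There exist a linear action of $\Sph^1$ on some $\C^N$ with positive weights and a
continuous equivariant map $\Psi\colon C^0(\Sph^2,W)\to\C^N$ such that $\Psi(u)\ne0$ for
every partial solution $u$ with $u(0,0)\in\overline{U}_{1/2}$.
\end{proposition}

\begin{proof}
Let $k$ be a smooth function supported in $U_1$ and equal to $1$ on $U_{3/4}$. Put
$k_s=k\circ\psi_s^{-1}$, so that $\partial_sk_s+dk_s(Y_s)=0$. For $0\le s\le S$ the
supports of the $k_s$ lie in a fixed compact subset of $\{a>b\}$. Choose smooth functions
$F_1,\dots,F_d$, compactly supported in $\{a>b\}$, whose differentials span the
cotangent space at each point of that compact set. Then
\[
dk_s\circ J_s=\sum_{i=1}^dq_i(s,{\cdot})\,dF_i
\]
for smooth real functions $q_i$ with compact support in $[0,S]\times\{a>b\}$.

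Let $u$ be as in the statement. On $\Sigma=[0,S]\times\Sph^1$ put
$\hat{q}_i(s,t)=q_i(s,v(s,t))$ and $\hat{F}_i=F_i\circ v$. By Lemma~\ref{lemma;neck} we
have $k_0(v(0,t))=1$, and by Lemma~\ref{lemma;escape} we have $k_S(v(S,t))=0$.
Equation~\eqref{equation;frame} gives $\partial_s(k_s\circ v)=-dk_s(J_s\partial_tv)$.
Integrating over $\Sigma$ we obtain
\begin{equation}\label{equation;one}
\sum_{i=1}^d\int_\Sigma\hat{q}_i\,\partial_t\hat{F}_i\,ds\,dt=1.
\end{equation}

On the supports of the $q_i$ and $F_i$ we have
$\abs{\partial_tv}\le\abs{\partial_sv}+C$. So the functions $\hat{q}_i$ and $\hat{F}_i$
are bounded in $W^{1,2}(\Sigma)$ independently of $u$. Expand $\hat{q}_i$ in the Neumann
eigenfunctions $\cos(\pi js/S)e^{2\pi ilt}$, where $j\ge0$ and $l\in\Z$. The terms with
$l=0$ contribute nothing to~\eqref{equation;one}. The terms with $j+\abs{l}>m$ have
total $L^2$-norm at most $C/m$, so we can fix $m$, independently of $u$, such that they
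contribute less than $1$. As the $\hat{q}_i$ are real, it follows that one of the
numbers
\[
\Psi_{hjl}(u)=\int_\Sigma q_h(s,v(s,t))\cos(\pi js/S)\,e^{-2\pi ilt}\,ds\,dt
\]
with $1\le h\le d$, $0\le j\le m$ and $1\le l\le m$ is nonzero. These numbers are
defined for every continuous $u$, depend continuously on $u$, and satisfy
$\Psi_{hjl}(\tau\cdot u)=e^{2\pi il\tau}\Psi_{hjl}(u)$. Take them as the components of
$\Psi$.
\end{proof}

\section{An equivariant family of spheres}\label{section;family}

To obtain compact moduli spaces we must keep the spheres away from the negative end of
$W$. Proposition~\ref{proposition;barrier} does this for $J$, but $J$ is not invariant
under the circle. We therefore place rotated copies of $J$ at $N+1$ different depths,
and let their angles vary in a family.

\subsection*{The equation}

Let $N$ be as in Proposition~\ref{proposition;fourier}. Choose successively, each far
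below the previous one, bounded open intervals $I_0,\dots,I_N$ and smooth functions
$\rho_0,\dots,\rho_N\colon W\to[0,1]$ of $\bar{a}$ with the following properties.
\begin{enumerate}
\item The length of $I_j$ exceeds $\ell(E,\sup I_j)$.
\item $\rho_j=1$ wherever $\bar{a}$ is within $C_0$ of $I_j$, and $\bar{a}$ is bounded
on the support of $\rho_j$.
\item The supports of the $\rho_j$ are disjoint and lie in $\{\bar{a}<b-C_0-1\}$.
\end{enumerate}
Let $\zeta\colon[0,1]\to[0,1]$ be smooth, equal to $0$ near $0$ and to $1$ on
$[(N+1)^{-1/2},1]$. For $z\in\Sph^{2N+1}\subset\C^{N+1}$ write
$z_j=\abs{z_j}e^{-2\pi i\tau_j}$, and put
\[
J_{z,s,t}=\J\Bigl(\bar{g}+\beta(s)\rho\,(\phi_{t*}g-\bar{g})
+\sum_{j=0}^N\zeta(\abs{z_j})\rho_j\,(\phi_{\tau_j*}g-\bar{g})\Bigr).
\]
This is smooth in all variables and independent of $(s,t)$ near the poles. We consider
pairs $(z,u)$, where $u\colon\Sph^2\to W$ is null-homotopic and
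\begin{equation}\label{equation;family}
\partial_su+J_{z,s,t}\bigl(\partial_tu-\beta(s)X_H(u)\bigr)=\nu_{z,s,t}(u).
\end{equation}
The \emph{perturbation} $\nu_{z,s,t}$ is a smooth family of vector fields on $W$, which
vanishes for $\abs{s}\ge1$ and is supported in $\phi_t(U_2)$.

Let $\tau\in\Sph^1$ act by $(z,u)\mapsto(e^{2\pi i\tau}z,\tau\cdot u)$. This action is
free. We have
\[
J_{e^{2\pi i\tau}z,s,t}=\phi_{-\tau*}J_{z,s,t+\tau},
\]
and we call $\nu$ \emph{equivariant} if it satisfies the same identity. In that case
the action preserves the set of solutions.

\subsection*{Compactness}

\begin{proposition}\label{proposition;compact}
Allow $\beta$ to be replaced by $\sigma\beta$ with $\sigma\in[0,1]$, both
in~\eqref{equation;family} and in $J_{z,s,t}$. Let $\nu$ range over a $C^\infty$-compact
set of sufficiently $C^0$-small perturbations. Then the set of all solutions with
$u(0,0)\in\overline{U}_1$ is compact in the $C^\infty$-topology. Those with $\sigma=1$
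and $\nu=0$ are partial solutions.
\end{proposition}

\begin{proof}
Use the metrics $\Omega({\cdot},J_{z,s,t}{\cdot})$. The equation gives
\[
\abs{\partial_su}^2-\langle\partial_su,\nu\rangle
=\Omega(\partial_su,\partial_tu)+\sigma\beta\,\partial_s(H\circ u).
\]
Since $\Omega$ is exact, the integral of the right-hand side is
$-\sigma\int\beta'H(u)\le2\sup\abs{H}\le E-1$. Hence
$\int\abs{\partial_su}^2\le E$ if $\nu$ is small. Where $a\circ v>b$ all the
$\rho_j\circ u$ vanish, and for $\sigma=1$ and $\nu=0$ the equation
becomes~\eqref{equation;frame}. This proves the last assertion.

Choose $j$ with $\abs{z_j}\ge(N+1)^{-1/2}$ and let $w=\phi_{-\tau_j}\circ u$. Where
$a\circ w\in I_j$ we have $\rho_j\circ u=1$, so $J_{z,s,t}=\phi_{\tau_j*}J$ and
$X_H=\nu=0$ along $u$. Thus $w$ is $J$-holomorphic there, of area at most $E$. The value
$a(w(0,0))$ lies above $I_j$, and by Proposition~\ref{proposition;barrier} the interval
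$a(w(\Sph^2))$ does not contain $I_j$. So $a\circ u$ is bounded below by a constant
$a_0$ which is the same for all solutions.

On $\{a\ge a_0-1\}$ the metric $\bar{g}$ has bounded geometry, and the coefficients
of~\eqref{equation;family} are bounded with all derivatives. The graph of $u$ in
$\Sph^2\times W$ is holomorphic for an almost complex structure which is uniformly tamed
by the sum of $\Omega$ and a fixed large area form on $\Sph^2$; see
\cite[Chapter~8]{MS12}. The symplectic area of the graph does not depend on $u$. By the
monotonicity lemma its diameter is bounded, so all the maps $u$ take values in one
compact subset of $W$. Since $W$ is exact, it contains no nonconstant holomorphic
spheres. The result now follows from Gromov compactness.
\end{proof}

Letting $\nu\to0$, we deduce from Proposition~\ref{proposition;compact},
Lemma~\ref{lemma;neck} and Proposition~\ref{proposition;fourier} that the following
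statements hold for all solutions of~\eqref{equation;family}, provided $\nu$ is
sufficiently $C^\infty$-small:
\begin{align}
u(0,0)\in\overline{U}_1&\implies
v(0,{\cdot})\text{ lies in $U_2$ and has diameter less than }1/8;
\label{equation;small}\\
u(0,0)\in\overline{U}_{1/2}&\implies\Psi(u)\ne0.\label{equation;nonzero}
\end{align}

\subsection*{The degree}

Let $\M$ be the set of solutions $(z,u)$ whose middle loop $v(0,{\cdot})$ lies in $U_1$.
For a generic small equivariant $\nu$, which we now fix, $\M$ is a manifold. To see this,
note that the action on $z$ is free, so a variation of $\nu$ at one value of $z$ extends
to an equivariant variation. We can therefore vary the right-hand side
of~\eqref{equation;family} arbitrarily near the point $(0,0)$ of the domain. By unique
continuation, a nonzero element of the cokernel of the linearized operator cannot vanish
near that point. So the universal moduli space is cut out transversally, and the
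Sard--Smale theorem applies.

As $u$ is null-homotopic, the linearized operator has index $2n$. Thus
$\dim\M=2N+1+2n$. The manifold $\M$ carries the canonical orientation of a moduli space
of closed curves, and $\Sph^1$ acts on it smoothly and freely. Using the chart, define
\[
c\colon\M\longrightarrow U_1,\qquad c(z,u)=\int_0^1v(0,t)\,dt.
\]
This map is $\Sph^1$-invariant.

\begin{lemma}\label{lemma;degree}
The map $(z,c)\colon\M\to\Sph^{2N+1}\times U_1$ is proper and of degree $\pm1$ over
$\Sph^{2N+1}\times U_{1/4}$.
\end{lemma}

\begin{proof}
For $r\in[0,1]$ let $c_r=(1-r)u(0,0)+rc$. This point lies in the convex hull of the
middle loop. If $c_r\in\overline{U}_{1/4}$, then by~\eqref{equation;small} the middle
loop lies in $U_{3/8}$. Hence, by Proposition~\ref{proposition;compact}, the maps
$(z,c_r)$ form a homotopy which is proper over $\Sph^{2N+1}\times U_{1/4}$. It suffices to
find the degree for $r=0$.

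Let $(z,y)$ be a regular value of $(z,c_0)$ with $y\in U_{1/4}$. By
\eqref{equation;small}, its preimage consists of \emph{all} solutions with this value of
$z$ and with $u(0,0)=y$. Deform $\beta$ to $0$ through the functions $\sigma\beta$, and
deform $\nu$ to $0$ along a generic path of small perturbations. By
Proposition~\ref{proposition;compact} the solutions with $u(0,0)=y$ form a compact
oriented one-dimensional cobordism. At its other end $u$ is holomorphic for an almost
complex structure independent of $(s,t)$. Since $\Omega$ is exact, the only solution
there is the constant map $y$, and it is regular.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem;cocompact}]
Let $y\in U_{1/4}$ be a regular value of $c$ and put $Z=c^{-1}(y)$. By
Lemma~\ref{lemma;degree}, $Z$ is a closed oriented $(2N+1)$-manifold with a free circle
action, and $z\colon Z\to\Sph^{2N+1}$ is an equivariant map of degree $\pm1$. It induces
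a map $Z/\Sph^1\to\C\mathbb{P}^N$ of degree $\pm1$. Hence the Euler class
$\varepsilon\in H^2(Z/\Sph^1;\Q)$ of the circle bundle $Z\to Z/\Sph^1$ satisfies
$\varepsilon^N\ne0$.

Let $l_1,\dots,l_N>0$ be the weights in Proposition~\ref{proposition;fourier}. The vector
bundle $(Z\times\C^N)/\Sph^1$ has Euler class $\pm l_1\cdots l_N\,\varepsilon^N\ne0$, so
every continuous section has a zero. But on $Z$ we have $u(0,0)\in U_{3/8}$
by~\eqref{equation;small}. So $\Psi$ defines a section which vanishes nowhere,
by~\eqref{equation;nonzero}. This contradiction shows that the standing assumption of
Section~\ref{section;level} is false.
\end{proof}

\section{Examples}\label{section;examples}

\subsection*{An aperiodic Lee flow}

The construction of Allais and Arnaud (see~\cite{AA24,Ar26}) shows that
Theorem~\ref{theorem;main} needs both the moment map and the compactness of the group.
On the torus $(\R/2\pi\Z)^4$ with coordinates $q_1,q_2,q_3,\varphi$ let
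\[
\eta=\cos\varphi\,dq_1+\sin\varphi\,dq_2,\qquad
\theta=c_1\,dq_1+c_2\,dq_2+dq_3,\qquad\omega=d_\theta\eta,
\]
where $c_1,c_2,1$ are independent over $\Q$. The Lee vector field is
\[
A=-\cos\varphi\,\frac{\partial}{\partial q_1}
-\sin\varphi\,\frac{\partial}{\partial q_2}
+(c_1\cos\varphi+c_2\sin\varphi)\frac{\partial}{\partial q_3}.
\]
On each three-torus $\varphi=\text{const}$ it is a nonzero constant vector in the kernel
of $\theta$, so it has no closed orbit. Translations in $q$ give a torus action which
preserves $\omega$ but has no moment map. The subgroup $\R^2$ of translations tangent to
$\ker\theta$ acts with moment map $\Phi^\xi=-\eta(\xi_M)$, but is not compact.

\subsection*{Semisimple groups}

A Hamiltonian action of a compact semisimple group on a strict conformal symplectic
manifold is never of Lee type~\cite[\S\,3]{CSY19}. Likewise, for a contact action of such
a group every nonzero component of the moment map changes sign, because its average over
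the group is zero. So no circle subgroup is a positive loop.
Theorems~\ref{theorem;main} and~\ref{theorem;weinstein} apply to these actions all the
same. Since the group has finite fundamental group, the strong Weinstein conjecture holds
in the contact case. It also holds for every nontrivial contact circle action with a
fixed point.

\subsection*{Contact mapping tori and hypersurfaces}

Let $Q$ be a closed connected cooriented contact manifold with a nontrivial circle action,
and let $F$ be an equivariant contactomorphism which preserves the coorientation. Lift $F$
to the symplectization and compose it with a large translation. The quotient by the
resulting map is a compact exact conformal symplectic manifold with a weakly Hamiltonian
circle action. These manifolds include the compact equivariant contact mapping tori of
rank one in~\cite[\S\,6]{CSY19}. Because Theorem~\ref{theorem;main} holds for every form
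in the conformal class, it also gives information on hypersurfaces which are not of
contact type.

\begin{corollary}\label{corollary;dense}
Let $M$ be as in Theorem~\ref{theorem;main}. Let $\Sigma\subset M$ be a closed cooriented
hypersurface whose dual class in $H^1(M;\R)$ is a nonzero multiple of $[\theta]$, and let
$\Sigma\times(-1,1)$ be a tubular neighborhood. Then $\Sigma\times\{s\}$ carries a closed
characteristic of $\omega$ for a dense set of values of $s$.
\end{corollary}

\begin{proof}
Given an open interval in $(-1,1)$, choose a function $\kappa$ supported in it such that
$\kappa(s)\,ds$ is cohomologous to $\theta$. After a conformal change, which does not
affect the characteristics, we may assume that $\theta=\kappa(s)\,ds$. Wherever the Lee
vector field is nonzero, $s$ lies in the given interval and the Lee field spans the
characteristic direction of $\Sigma\times\{s\}$. Now apply Theorem~\ref{theorem;main}.
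\end{proof}

\begin{remark}
Take $F$ to be the identity and the translation large. Then
Corollary~\ref{corollary;dense} gives closed characteristics near every closed connected
hypersurface which separates the two ends of the symplectization of $Q$.
\end{remark}

\end{document}
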